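\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\tor}{Tor}
\DeclareMathOperator{\ext}{Ext}
\DeclareMathOperator{\hm}{Hom}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\h}{ht}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{tr}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\pp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
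\newcommand{\PP}{\mathbb P}
\newcommand{\uf}{\underline f}
\newcommand{\ug}{\underline g}

\begin{document}

\title{Cohomological support and the Jacobian ideal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a local ring of an affine, formal or complex analytic scheme in characteristic zero. We prove that $R$ is regular as soon as its Jacobian ideal has finite projective dimension. More generally, every nonzero proper Fitting ideal of the module of differentials has infinite projective dimension. No reducedness or depth hypothesis is needed. The proof descends to a complete intersection, and shows that there the Jacobian ideal annihilates no nonzero module of finite projective dimension. We also obtain sharp lower bounds on cohomological supports. Finally we show, in any characteristic, that an ideal $I$ of finite projective dimension is generated by a regular sequence if a single module $I^j/I^{j+1}$ with $j\ge1$ has finite projective dimension over the quotient by $I$.
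\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\mm,k)$ be a local ring and $M$ a finitely generated $R$-module. When $R$ is a complete intersection, the cohomological support $V^*(M)$ of \cite{Av89,AB} is a projective algebraic set which is empty exactly when $M$ has finite projective dimension. Dao and Sanders \cite{DS} computed it for tensor products of Tor-independent modules, and asked how it behaves on the modules $\tor_i(M,N)$; see also \cite{IPS}. They also formulated conjectures, in the tradition of Peskine and Szpiro, restricting the ordinary support of a module of finite projective dimension. Restrictions of that kind can fail, by recent work of Ma \cite{Ma}. In this paper we find a restriction on the \emph{annihilator} of such a module, and use it to prove a homological form of the Jacobian criterion.

We call $R$ \emph{geometric} if it is a localization of a quotient of a polynomial ring or a power series ring over a field, or of a ring of convergent complex power series. Its Jacobian ideal $J(R)$ is the smallest nonzero Fitting ideal of its module of differentials. In characteristic zero, the classical criterion says that $R$ is regular if and only if $J(R)=R$. Our main result is the following.

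\begin{theorem}[Corollary \ref{criterion}]\label{introA}
Let $R$ be a geometric local ring over a field of characteristic zero. Then $R$ is regular if and only if $\pd_R J(R)<\infty$. More generally, if $F$ is any Fitting ideal of the module of differentials, then every nonzero proper ideal lying between $F$ and its integral closure has infinite projective dimension.
\end{theorem}

The idea that freeness can be weakened to finite projective dimension in criteria of this type goes back to Vasconcelos \cite{Va}. His conjecture on the conormal module was proved for graded algebras in characteristic zero by Avramov and Herzog \cite{AH}, and in general by Briggs \cite{Br}; see also \cite{BI}. For the Jacobian ideal, the earlier results known to us concern special cases. Lipman \cite{Li} treated the case where $J(R)$ is free. For hypersurfaces, the case $\pd J(R)\le 1$ follows from work of Scheja and Storch \cite{SS72}. The integral closure of $J(R)$ is accessible through the special homological properties of integrally closed ideals; see \cite{CHKV}. Theorem \ref{introA} fails in positive characteristic, but there one can still conclude that $R$ is a complete intersection (Proposition \ref{anychar}).

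The proof has two steps. The first produces a complete intersection over which $R$, and hence $R/F$, has finite projective dimension, and whose Jacobian minors annihilate $R/F$. The second shows that no nonzero module can have both properties. It is the case $r=c$ of the next result.

\begin{theorem}[Theorem \ref{ann} and Corollary \ref{supportbound}]\label{introB}
Let $R$ be a geometric local ring over a field of characteristic zero, defined by a regular sequence $f_1,\dots,f_c$, and let $1\le r\le c$. If a nonzero finitely generated module $M$ is annihilated by the $r\times r$ minors of the Jacobian matrix, then $\dim V^*(M)\ge c-r$. In particular $\pd_R M=\infty$.
\end{theorem}

The bound is attained for all $r$ and $c$. One consequence bears on the questions in \cite[Section 7]{DS}: for $i>\dim R$, the cohomological support of $\tor_i(M,N)$ is empty only when this module is zero.

The first step does not depend on the characteristic. It also extends the theorem of Briggs, which is the case $j=1$ below, to all graded pieces of the normal cone.

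\begin{theorem}[Theorem \ref{higher}]\label{introC}
Let $I$ be a proper ideal of finite projective dimension in a local ring $Q$. If $I^j/I^{j+1}$ has finite projective dimension over $Q/I$ for some $j\ge1$, then $I$ is generated by a regular sequence.
\end{theorem}

Section 2 fixes notation and recalls the results we use. Section 3 treats annihilators over complete intersections by means of a trace computation. Section 4 contains the descent step. The two are combined in Section 5 to prove Theorem \ref{introA}. Section 6 gives the applications to cohomological supports and to higher conormal modules. The examples in Section 7 show that the hypotheses are needed, and lead to two questions.

\section{Background}

All rings are commutative, and local rings are noetherian. Modules denoted $M$ or $N$ are finitely generated. The terms of a complex need not be.

\subsection{Jacobian ideals}

Let $K$ be a field, and let $P$ be one of the rings
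\[K[X_1,\dots,X_e],\qquad K[[X_1,\dots,X_e]],\qquad \mathbb C\{X_1,\dots,X_e\},\]
with $K=\mathbb C$ in the last case.

\begin{definition}\label{geometric}
A \emph{geometric local ring} over $K$ is a ring $R=Q/I$, where $Q$ is the localization of $P$ at a prime ideal and $I$ is a proper ideal of $Q$. For $r\ge1$, let $J_r\subseteq R$ be the ideal generated by the $r\times r$ minors of the matrices $(\partial g_i/\partial X_j)$ with $g_1,\dots,g_r\in I$. Set $J_0=R$. The \emph{Jacobian ideal} $J(R)$ is the smallest nonzero ideal among the $J_r$.
\end{definition}

Each $\partial/\partial X_j$ induces an $R$-linear map $I/I^2\to R$. The cokernel of the resulting map $I/I^2\to R^e$ is the module of differentials of $R$, understood in the universally finite sense in the two analytic cases. The $J_r$ are its Fitting ideals. In characteristic zero this module is free if and only if $R$ is regular \cite{Ku,SS72}. Equivalently,
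\begin{equation}\label{classical}
R\text{ is regular}\iff J(R)=R.
\end{equation}
If in addition $R$ is reduced and equidimensional, then $J(R)=J_c$ with $c=\h I$.

The next lemma lets us treat the three kinds of rings $P$ at the same time.

\begin{lemma}\label{coordinates}
Suppose $K$ is infinite. Let $\pp$ be a prime of $P$ of height $n$, and set $Q=P_\pp$. After a $K$-linear change of variables, there are $n$ of the variables, say $z_1,\dots,z_n$, and a field $K\subseteq L\subseteq Q$ with the following properties.
\begin{enumerate}
\item The derivations $\partial/\partial z_j$ are $L$-linear.
\item $Q$ is flat over the polynomial ring $L[z]=L[z_1,\dots,z_n]$.
\item If $M$ is a $Q$-module of finite length, then $\dim_LM<\infty$ and the natural map $Q\otimes_{L[z]}M\to M$ is bijective.
\end{enumerate}
\end{lemma}

\begin{proof}
By Noether normalization, after a linear change we can write the variables as $y_1,\dots,y_{e-n},z_1,\dots,z_n$ so that $P/\pp$ is a finite extension of $A$. Here $A\subseteq P$ is the ring of polynomials, formal power series or convergent power series in the $y_i$. Let $L\subseteq Q$ be the fraction field of $A$. Then (1) holds.

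Let $\nn$ be the maximal ideal of $Q$. For each $s\ge1$ the ring $P/\pp^s$ is finite over $A$. It is generated as an $A$-algebra by the $z_j$; in the analytic cases this follows from Nakayama's lemma. The ring $(P/\pp^s)\otimes_AL$ is artinian and local, so it equals $Q/\nn^s$. Hence $Q/\nn^s$ is finite dimensional over $L$ and is a quotient of $L[z]$.

It follows that $L[z]_{\nn\cap L[z]}\to Q$ induces a surjection on completions. Both completions are regular of dimension $n$, so this surjection is an isomorphism. This gives (2) and (3).
\end{proof}

\subsection{Resolutions}

We use the following theorem of Auslander and Buchsbaum several times.

\begin{theorem}[{\cite[Corollary 1.4.7]{BH}}]\label{regularelement}
In a local ring, a nonzero ideal of finite projective dimension contains a nonzerodivisor.
\end{theorem}

A complex $T$ of $R$-modules is \emph{semifree} if it has a homogeneous basis $\bigsqcup_{s\ge0}\mathcal B_s$ such that the differential maps each $\mathcal B_s$ into the span of $\bigsqcup_{s'<s}\mathcal B_{s'}$. Every complex, bounded or not, receives a quasi-isomorphism from a semifree complex. If $T$ is semifree, then $\hm_R(T,-)$ and $T\otimes_R-$ preserve quasi-isomorphisms. In particular, a quasi-isomorphism between semifree complexes is a homotopy equivalence. See \cite[Chapter 5]{CFH}, and see \cite[Section 1.3]{Av98} for the version for bounded below dg modules.

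We also need the standard resolution over a hypersurface.

\begin{theorem}[{\cite{Sh}, \cite[Theorems 7.1 and 7.2]{Ei}}]\label{shamash}
Let $f$ be a nonzerodivisor of a ring $Q$, and let $G$ be a $Q$-free resolution of a module $M$ with $fM=0$. There are endomorphisms $\sigma_s$ of $G$ of degree $2s-1$, for $s\ge0$, such that $\sigma_0$ is the differential and
\[\sigma_0\sigma_1+\sigma_1\sigma_0=f,\qquad \sum_{s+t=l}\sigma_s\sigma_t=0\quad\text{for }l\ge2.\]
The modules $\bigoplus_{j\ge0}G_{m-2j}/fG_{m-2j}$, for $m\ge0$, form a $Q/(f)$-free resolution of $M$. The components of its differential are the maps $\sigma_s$.
\end{theorem}

\subsection{Cohomological supports}

Let $(Q,\nn,k)$ be a local ring and $\uf=f_1,\dots,f_c$ a regular sequence. Fix a flat local extension $Q\to\widetilde Q$ whose maximal ideal is $\nn\widetilde Q$ and whose residue field is the algebraic closure $\bar k$. Let $M$ be a $Q/(\uf)$-module with $\pd_QM<\infty$. Then $\ext^*_{Q/(\uf)}(M,k)$ is finitely generated over the ring of cohomological operators $k[\chi_1,\dots,\chi_c]$. We write $V^*(\uf;M)\subseteq\PP^{c-1}_{\bar k}$ for its support, and $V^*(M)$ when the sequence is understood.

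\begin{theorem}[{\cite[Section 3]{Av89}, \cite[Section 2]{AB}}]\label{supports}
With this notation the following hold.
\begin{enumerate}
\item $\dim V^*(\uf;M)=\cx_{Q/(\uf)}M-1$, where $\cx$ denotes complexity. In particular, $V^*(\uf;M)$ is empty if and only if $\pd_{Q/(\uf)}M<\infty$.
\item Let $a_1,\dots,a_c\in\widetilde Q$ be elements, at least one of them a unit. The point $(\bar a_1:\dots:\bar a_c)$ lies in $V^*(\uf;M)$ if and only if $\widetilde Q\otimes_QM$ has infinite projective dimension over $\widetilde Q/(\sum a_if_i)$.
\end{enumerate}
\end{theorem}

\section{Annihilators over complete intersections}

This section is devoted to the following theorem.

\begin{theorem}\label{ann}
Let $R=Q/(f_1,\dots,f_c)$ be a geometric local ring over a field of characteristic zero, where $f_1,\dots,f_c$ is a regular sequence. If $M\neq0$ and $\pd_RM<\infty$, then $J_cM\ne0$.
\end{theorem}

When $\dim R=0$, this is the classical fact that the Jacobian determinant is nonzero in $R$. Our proof uses the difference quotients and the trace familiar from that case; see \cite{SS75}. The use of derivatives of resolutions to compute lengths is developed in \cite{ALJ}. Lower bounds on the Loewy lengths of modules of finite projective dimension, which are related in spirit, can be found in \cite{ABIM}.

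Let $E=Q\langle e_1,\dots,e_c\rangle$ be the Koszul complex on $f_1,\dots,f_c$, viewed as a dg algebra. The augmentation $E\to R$ is a quasi-isomorphism. We first record what finite projective dimension says about top degree cycles.

\begin{lemma}\label{topcycles}
Let $M$ be an $R$-module with $\pd_RM\le n-c$. Let $C$ be a dg $E$-module which consists of free $Q$-modules and is concentrated in degrees $0,\dots,n$. Suppose there is a surjective $E$-linear quasi-isomorphism $C\to M$. Then, for every $Q$-module $N$, each cycle of degree $n$ in $N\otimes_QC$ belongs to
\[e_1\cdots e_c\,(N\otimes_QC)_{n-c}.\]
\end{lemma}

\begin{proof}
Set $d=n-c$, and let $F$ be an $R$-free resolution of $M$ of length at most $d$. We construct semifree dg $E$-modules $G^{(i)}$, with bases in degrees $0,\dots,i$, and $E$-linear quasi-isomorphisms $G^{(i)}\to F_{\le i}$.

Begin with $G^{(-1)}=0$, and suppose $G^{(i-1)}$ has been constructed. Let $b$ be a basis element of $F_i$. Then $\partial b$ is a cycle of $F_{\le i-1}$ of degree $i-1$. There are no nonzero boundaries in that degree, so $\partial b$ is the image of a cycle $g_b$ of $G^{(i-1)}$. For each $b$, adjoin a free generator of degree $i$ with differential $g_b$, and map it to $b$. Since $E\to R$ is a quasi-isomorphism, the five lemma shows that the resulting map $G^{(i)}\to F_{\le i}$ is one too.

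Put $G=G^{(d)}$. The map $G\to M$ lifts to an $E$-linear quasi-isomorphism $\psi\colon G\to C$. Both sides are bounded complexes of free $Q$-modules, so $N\otimes_Q\psi$ is a quasi-isomorphism. As $C_{n+1}=0$, each cycle of degree $n$ in $N\otimes_QC$ is the image of an element of $N\otimes_QG_n$. Finally, $G_n=e_1\cdots e_cG_d$, because $G$ is generated in degrees at most $d$ and $E$ vanishes above degree $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ann}]
Suppose that $J_cM=0$. After localizing at a minimal prime of $M$, we may assume that $M$ has finite length. Put $n=\dim Q$, and choose $L$ and $z_1,\dots,z_n$ as in Lemma \ref{coordinates}. The linear change of variables does not alter $J_c$. By the Auslander--Buchsbaum formula, $\pd_RM\le n-c$.

Set $B=Q/\ann_QM$ and
\[\zeta_j=z_j\otimes1-1\otimes z_j\in Q\otimes_LB.\]
Let $\mathcal K=(Q\otimes_LB)\langle\theta_1,\dots,\theta_n\rangle$ be the Koszul complex on $\zeta_1,\dots,\zeta_n$, and put $C=\mathcal K\otimes_BM$. We let $Q$ act through the left tensor factor. Then $C$ is obtained from the standard $L[z]$-free resolution of $M$ by applying $Q\otimes_{L[z]}-$. By Lemma \ref{coordinates}, $C$ is a $Q$-free resolution of $M$ of length $n$.

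The same argument with $B$ in place of $M$ shows that the kernel of the multiplication map $\mu\colon Q\otimes_LB\to B$ is generated by the $\zeta_j$. Since $f_i$ is zero in $B$, we can write
\[f_i\otimes1=\sum_{j=1}^n a_{ij}\zeta_j\qquad\text{with }a_{ij}\in Q\otimes_LB.\]
Applying $(\partial/\partial z_j)\otimes1$ and then $\mu$ gives $\mu(a_{ij})=\partial f_i/\partial z_j$ in $B$. For a subset $S\subseteq\{1,\dots,n\}$ of size $c$, let $\Delta_S$ be the corresponding maximal minor of $(a_{ij})$. Then $\mu(\Delta_S)$ is a Jacobian minor, so it is zero in $B$ by assumption. Hence
\begin{equation}\label{minors}
\Delta_S\in(\zeta_1,\dots,\zeta_n)\qquad\text{for all }S.
\end{equation}

The assignment $e_i\mapsto\sum_ja_{ij}\theta_j$ defines a morphism of dg $Q$-algebras $E\to\mathcal K$, and it sends $e_1\cdots e_c$ to $\sum_S\Delta_S\theta_S$. This makes $C$ a dg $E$-module, and the augmentation $C\to M$ is $E$-linear.

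Now take $N=\hm_L(M,L)$. Then $N\otimes_QC$ is the Koszul complex on the $\zeta_j$ with coefficients in
\[N\otimes_LM\cong\hm_L(M,M).\]
On this module $\zeta_j$ acts by $w\mapsto wz_j-z_jw$. Thus $\mathrm{id}_M\,\theta_1\cdots\theta_n$ is a cycle of degree $n$. By Lemma \ref{topcycles} there are $L$-linear endomorphisms $w_S$ of $M$ such that
\[\mathrm{id}_M=\sum_S\Delta_S\cdot w_S.\]
By \eqref{minors}, the right side is a sum of commutators. Taking traces over $L$ gives
\[\dim_LM=\tr(\mathrm{id}_M)=0\quad\text{in }L.\]
This is impossible, since $M\ne0$ and $L$ has characteristic zero.
\end{proof}

\section{Descent to hypersurfaces}

In this section $(Q,\nn,k)$ is an arbitrary local ring, $I$ is a proper ideal, and $R=Q/I$ has maximal ideal $\mm$. We assume throughout that $\pd_QR<\infty$.

\begin{theorem}\label{descent}
Let $N$ be an $R$-module of finite projective dimension, and let $\alpha\colon I/I^2\to N$ be $R$-linear. If $f\in I$ is a nonzerodivisor of $Q$ with $\alpha(f)\notin\mm N$, then
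\[\pd_{Q/(f)}R<\infty.\]
\end{theorem}

\begin{remark}\label{credit}
The idea of mapping the conormal module to a module of finite projective dimension is due to Briggs \cite{Br}, who showed that such maps produce radical elements in the homotopy Lie algebra. Briggs, Grifo and Pollitz \cite{BGP} showed that radical elements confine the cohomological support of $R$ to a hyperplane. When $Q$ is regular and $I\subseteq\nn^2$, Theorem \ref{descent} follows by combining these two results. We give a different and direct proof. It applies to every $Q$, and this is what allows the theorem to be iterated.
\end{remark}

We encode the asymptotic homology of $R$ over $Q/(f)$ in a matrix factorization whose terms are flat, but possibly not finitely generated. The periodicity operator of this factorization is invertible, whereas the Eisenbud operators of a semifree complex are locally nilpotent. The map $\alpha$ will force the two to agree.

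\begin{lemma}\label{factorization}
Let $f\in I$ be a nonzerodivisor of $Q$. There are flat $Q$-modules $\widetilde Y_m$, for $m\in\mathbb Z$, and maps $\delta\colon\widetilde Y_m\to\widetilde Y_{m-1}$, both depending only on the parity of $m$, with the following properties.
\begin{enumerate}
\item $\delta^2$ is multiplication by $f$.
\item The complex $Y=\widetilde Y/I\widetilde Y$ satisfies $H_m(Y)\cong\tor_m^{Q/(f)}(k,R)$ for $m\gg0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G$ be the minimal $Q$-free resolution of $k$, with maps $\sigma_s$ as in Theorem \ref{shamash}. Set
\[\widetilde Y_m=\prod_{i\equiv m\ (\mathrm{mod}\ 2)}G_i,\qquad \delta(y)_i=\sum_{s\ge0}\sigma_s(y_{i-2s+1}).\]
The sums are finite, and $\delta^2=f$. Since $Q$ is noetherian, $\widetilde Y_m$ is flat and $Y_m=\prod_{i\equiv m}G_i\otimes_QR$.

Let $Y'_m\subseteq Y_m$ consist of the elements $y$ with $y_i=0$ for all $i\le m$. Then $Y'$ is a subcomplex, and $Y/Y'$ is the resolution of Theorem \ref{shamash} tensored with $R$. It therefore suffices to show that $H_m(Y')=0$ when $m+2>\pd_QR$.

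Let $y\in Y'_m$ be a nonzero cycle, and let $y_i$ be its lowest nonzero component. Then $i\ge m+2$ and $\sigma_0(y_i)=\delta(y)_{i-1}=0$. As $\tor_i^Q(k,R)=0$, we have $y_i=\sigma_0(w_{i+1})$ for some $w_{i+1}\in G_{i+1}\otimes_QR$. The cycle $y-\delta(w_{i+1})$ has no components of index less than $i+2$. Repeating this step gives an element $w=(w_{i+1},w_{i+3},\dots)$ of $Y'_{m+1}$ with $\delta(w)=y$.
\end{proof}

The next lemma is standard. We include a proof because our complexes are unbounded.

\begin{lemma}\label{nakayama}
Let $T$ be a semifree complex of $R$-modules with $\mm H(T)=0$. If $T\otimes_Rk$ is exact, then $T$ is exact.
\end{lemma}

\begin{proof}
By induction on the total length of the homology, $T\otimes_RW$ is exact for every bounded complex $W$ with homology of finite length. Let $x_1,\dots,x_l$ generate $\mm$, and let $T^{(i)}$ be the tensor product of $T$ with the Koszul complex on $x_1,\dots,x_i$. Then $T^{(l)}$ is exact, and each $H(T^{(i)})$ is annihilated by a power of $\mm$. If $T^{(i)}$ is exact, then $x_i$ acts bijectively on $H(T^{(i-1)})$, so $T^{(i-1)}$ is exact. Hence $T=T^{(0)}$ is exact.
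\end{proof}

\begin{proof}[Proof of Theorem \ref{descent}]
Take $\widetilde Y$ and $Y$ as in Lemma \ref{factorization}. Let $\chi$ be the automorphism of degree $-2$ given by the identity maps $\widetilde Y_m\to\widetilde Y_{m-2}$. With this notation $\delta^2=f\chi$. By periodicity and Lemma \ref{factorization}(2), we have $\mm H(Y)=0$, and it suffices to prove that $Y$ is exact.

Choose a semifree resolution $\varphi\colon T\to Y$ over $R$, with basis $\bigsqcup_s\mathcal B_s$. There is a chain map $\chi'\colon T\to T$ of degree $-2$ with $\varphi\chi'$ homotopic to $\chi\varphi$. It is a quasi-isomorphism, and hence a homotopy equivalence.

Let $\widetilde T$ be the graded free $Q$-module on the same basis. Lift $\varphi$ to a graded map $\widetilde\varphi\colon\widetilde T\to\widetilde Y$. Lift the differential of $T$ to an endomorphism $\widetilde\partial$ of $\widetilde T$ that still maps $\mathcal B_s$ into the span of $\bigsqcup_{s'<s}\mathcal B_{s'}$. Since $\widetilde\partial^2$ has image in $I\widetilde T$ and commutes with $\widetilde\partial$, it induces a chain map of degree $-2$
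\[t\colon T\longrightarrow I\widetilde T/I^2\widetilde T=T\otimes_RI/I^2.\]

The map $\eta=\delta\widetilde\varphi-\widetilde\varphi\widetilde\partial$ has image in $I\widetilde Y$, and it satisfies
\begin{equation}\label{homotopy}
\delta\eta+\eta\widetilde\partial=\delta^2\widetilde\varphi-\widetilde\varphi\widetilde\partial^2=f\chi\widetilde\varphi-\widetilde\varphi\widetilde\partial^2.
\end{equation}
By flatness, $I\widetilde Y/I^2\widetilde Y=Y\otimes_RI/I^2$. We reduce \eqref{homotopy} modulo $I^2$ and apply $\alpha$. Setting $u=\alpha(f)$, we find that the two chain maps
\[T\longrightarrow T\otimes_RN,\qquad x\mapsto(1\otimes\alpha)t(x)\quad\text{and}\quad x\mapsto\chi'(x)\otimes u,\]
become homotopic after composition with $\varphi\otimes N$.

The cone of $\varphi$ is an exact complex of flat $R$-modules. By induction on the finite number $\pd_RN$, it remains exact after tensoring with $N$. So $\varphi\otimes N$ is a quasi-isomorphism. Since $T$ is semifree, the two chain maps above are themselves homotopic.

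As $u\notin\mm N$, there is an $R$-linear map $\lambda\colon N\to k$ with $\lambda(u)=1$. Composing with $\lambda$, we conclude that $(1\otimes\lambda\alpha)t$ and $\chi'$ induce the same endomorphism of $H(T\otimes_Rk)$. The first of these maps sends each $\mathcal B_s$ into the span of $\bigsqcup_{s'<s}\mathcal B_{s'}$, so the endomorphism is locally nilpotent. The second is a homotopy equivalence, so the endomorphism is bijective. Therefore $H(T\otimes_Rk)=0$. By Lemma \ref{nakayama}, $T$ is exact, and so is $Y$.
\end{proof}

Minors are alternating in their rows, so the following form of the theorem is the one we need.

\begin{corollary}\label{alternating}
Let $N$ be an $R$-module of finite projective dimension. Suppose that $\beta\colon\bigwedge^r_R(I/I^2)\to N$ is an $R$-linear map whose image is not contained in $\mm N$. Then $I$ contains a $Q$-regular sequence $f_1,\dots,f_r$ such that
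\[\pd_{Q/(f_1,\dots,f_r)}R<\infty.\]
\end{corollary}

\begin{proof}
We use induction on $r$, the case $r=0$ being our standing hypothesis. For $r\ge1$, choose $g_1,\dots,g_r\in I$ with $\beta(g_1\wedge\dots\wedge g_r)\notin\mm N$. Define
\[\alpha(g)=\beta(g\wedge g_2\wedge\dots\wedge g_r).\]
The elements $g\in I$ with $\alpha(g)\in\mm N$ form an ideal $\fb\subsetneq I$. By Theorem \ref{regularelement}, $I$ is contained in no associated prime of $Q$. Prime avoidance now gives a nonzerodivisor $f_1\in I\setminus\fb$, and Theorem \ref{descent} shows that $\pd_{Q/(f_1)}R<\infty$.

Put $I'=I/(f_1)$, so that $I'/I'^2=I/(I^2+(f_1))$. The rule $\omega\mapsto\beta(f_1\wedge\omega)$ gives a well-defined map $\bigwedge^{r-1}_R(I'/I'^2)\to N$, whose image is not contained in $\mm N$. The induction hypothesis, applied to $Q/(f_1)\to R$, supplies $f_2,\dots,f_r$.
\end{proof}

\section{The Jacobian criterion}

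We now combine the two preceding sections. The notation is that of Definition \ref{geometric}.

\begin{theorem}\label{main}
Let $(R,\mm)$ be a geometric local ring over a field of characteristic zero, and let $\fa$ be a proper ideal of finite projective dimension. If $J_r\subseteq\fa$, then $J_r\subseteq\mm\fa$.
\end{theorem}

\begin{proof}
Since $\fa$ is proper, $r\ge1$. Suppose that $J_r\not\subseteq\mm\fa$. Then there are indices $j_1,\dots,j_r$ for which the image of the $R$-linear map
\[\beta\colon\textstyle\bigwedge^r_R(I/I^2)\longrightarrow\fa,\qquad g_1\wedge\dots\wedge g_r\longmapsto\det\bigl(\partial g_i/\partial X_{j_l}\bigr),\]
is not contained in $\mm\fa$. The ring $Q$ is regular, so $\pd_QR<\infty$. By Corollary \ref{alternating}, $I$ contains a regular sequence $f_1,\dots,f_r$ such that $R$ has finite projective dimension over
\[R'=Q/(f_1,\dots,f_r).\]

The nonzero module $R/\fa$ has finite projective dimension over $R$, and hence over $R'$. The $r\times r$ Jacobian minors of $f_1,\dots,f_r$ map into $J_r\subseteq\fa$, so they annihilate $R/\fa$. This contradicts Theorem \ref{ann} for $R'$.
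\end{proof}

\begin{corollary}\label{criterion}
Let $R$ be a geometric local ring over a field of characteristic zero.
\begin{enumerate}
\item If $\fa$ is a nonzero proper ideal with $J_r\subseteq\fa\subseteq\overline{J_r}$ for some $r$, then $\pd_R\fa=\infty$.
\item $R$ is regular if and only if $\pd_RJ(R)<\infty$.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that $\fa$ is as in (1) and has finite projective dimension. Since $\fa$ is integral over $J_r$, we have $\fa^{s+1}=J_r\fa^s$ for some $s$. Theorem \ref{main} gives $\fa^{s+1}\subseteq\mm\fa^{s+1}$, so $\fa$ is nilpotent. This contradicts Theorem \ref{regularelement}.

If $\pd_RJ(R)<\infty$, then $J(R)=R$ by (1), and $R$ is regular by \eqref{classical}. The converse is clear.
\end{proof}

The characteristic entered only through the trace in Section 3 and through \eqref{classical}. Without any assumption on it we still have the following.

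\begin{prop}\label{anychar}
Let $R=Q/I$ be a geometric local ring over any field, and put $c=\h I$. If $J_c$ is nonzero and has finite projective dimension, then $R$ is a complete intersection.
\end{prop}

\begin{proof}
By Nakayama's lemma, $J_c\ne\mm J_c$. As in the proof of Theorem \ref{main}, Corollary \ref{alternating} gives a regular sequence $f_1,\dots,f_c$ in $I$ such that $I/(f_1,\dots,f_c)$ has finite projective dimension over $Q/(f_1,\dots,f_c)$. This ideal has grade zero, so it vanishes by Theorem \ref{regularelement}.
\end{proof}

\section{Corollaries of Theorems \ref{ann} and \ref{descent}}

\subsection{Lower bounds on cohomological supports}

In this subsection $R=Q/(\uf)$ is a geometric local ring over a field of characteristic zero, and $\uf=f_1,\dots,f_c$ is a regular sequence.

\begin{corollary}\label{supportbound}
Let $1\le r\le c$. If $M\ne0$ and $J_rM=0$, then $V^*(M)$ meets every linear subspace of $\PP^{c-1}$ of dimension $r-1$ that is defined over $k$. Consequently
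\[\dim V^*(M)\ge c-r\qquad\text{and}\qquad\cx_RM\ge c-r+1.\]
\end{corollary}

\begin{proof}
Let $H$ be such a subspace. It is spanned by the classes of elements $\ug=g_1,\dots,g_r$ that form part of a minimal generating set of $(\uf)$. The sequence $\ug$ is regular, and Theorem \ref{supports}(2) identifies $V^*(\ug;M)$ with $V^*(\uf;M)\cap H$.

The maximal Jacobian minors of $\ug$ annihilate $M$. By Theorem \ref{ann}, $M$ has infinite projective dimension over $Q/(\ug)$. So the intersection is nonempty by Theorem \ref{supports}(1).

Since $k$ is infinite, a closed set of dimension less than $c-r$ misses some such $H$. This proves the inequalities.
\end{proof}

Two modules over a complete intersection satisfy $\tor_{\gg0}(M,N)=0$ if and only if their cohomological supports are disjoint \cite[Theorem 6.1]{AB}. We thus obtain an obstruction to Tor-independence that involves only annihilators.

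\begin{corollary}
Let $M$ and $N$ be nonzero modules with $J_rM=0$ and $J_sN=0$, where $r,s\ge1$ and $r+s\le c+1$. Then $\tor_i^R(M,N)\neq0$ for infinitely many $i$.
\end{corollary}

\begin{proof}
We have $\cx M+\cx N\ge 2c-r-s+2>c\ge\codim R$. Computed from a minimal Cohen presentation, the supports are closed subsets of $\PP^{\codim R-1}$ of dimensions $\cx M-1$ and $\cx N-1$. They must therefore meet.
\end{proof}

We turn to the supports of the Tor modules themselves. The following lemma is a form of the known fact that the Jacobian ideal annihilates stable homology; see \cite{Wa}. We give a short proof in our setting.

\begin{lemma}\label{stable}
If $M$ is maximal Cohen--Macaulay and $x\in J_c$, then multiplication by $x$ on $M$ factors through a free $R$-module.
\end{lemma}

\begin{proof}
We may assume that $x=\det(D_jf_i)$, where $D_1,\dots,D_c$ are partial derivatives. Let $(F,\partial)$ be a finite $Q$-free resolution of $M$ of length $c$. Choose homotopies $h_i$ with $\partial h_i+h_i\partial=f_i$. Fix bases of the terms of $F$, and let $a_j$ be obtained by applying $D_j$ to the entries of $\partial$.

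Differentiating $\partial^2=0$ shows that $a_j$ anticommutes with $\partial$. Thus both $a_j$ and $h_i$ act on the homology of $\bar F=F\otimes_QR$. Differentiating the equation for $h_i$ shows that
\[a_jh_i+h_ia_j=D_jf_i\quad\text{on }H(\bar F).\]
Each $a_j$ annihilates $H_0(\bar F)=M$. Moving the $a_j$ to the right, one at a time, therefore gives $a_1\cdots a_ch_c\cdots h_1=x$ on $M$. This map factors as
\[M\longrightarrow H_c(\bar F)\subseteq\bar F_c\xrightarrow{\ a_1\cdots a_c\ }\bar F_0\longrightarrow M.\qedhere\]
\end{proof}

\begin{corollary}
Let $M\ne0$ and $i>\dim R-\depth M$. Then each of the modules $\tor_i^R(M,N)$ and $\ext^i_R(M,N)$ either is zero or has nonempty cohomological support.
\end{corollary}

\begin{proof}
The syzygy of $M$ of order $\dim R-\depth M$ is maximal Cohen--Macaulay. By Lemma \ref{stable}, both modules are annihilated by $J_c$. Now apply Theorem \ref{ann}.
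\end{proof}

\subsection{Higher conormal modules}

We return to arbitrary local rings.

\begin{theorem}\label{higher}
Let $I$ be a proper ideal of finite projective dimension in a local ring $(Q,\nn,k)$, and put $R=Q/I$. If $\pd_R(I^j/I^{j+1})<\infty$ for some $j\ge1$, then $I$ is generated by a regular sequence.
\end{theorem}

\begin{proof}
The hypotheses ascend along $Q\to\widetilde Q$. The grade and the number of generators of $I$ are unchanged, so the conclusion descends. We may therefore assume that $k$ is algebraically closed.

Put $c=\grade I$, and consider the fibre cone $\mathcal F=\bigoplus_{s\ge0}I^s/\nn I^s$. Let $\fb\subseteq I$ be the ideal of elements whose classes in $I/\nn I$ are nilpotent in $\mathcal F$. The reduced ring of $\mathcal F$ is generated by $I/\fb$. Hence
\[\dim_kI/\fb\ge\dim\mathcal F\ge\h I\ge c.\]
By prime avoidance there is a regular sequence $\uf=f_1,\dots,f_c$ in $I$ whose classes in $I/\fb$ are linearly independent.

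Let $f=\sum a_if_i$, with some $a_i$ a unit. Then $f$ is a nonzerodivisor and $f\notin\fb$, so $f^j\notin\nn I^j$. The map
\[I/I^2\longrightarrow I^j/I^{j+1},\qquad g\longmapsto gf^{j-1},\]
therefore sends $f$ to a minimal generator. By Theorem \ref{descent}, $\pd_{Q/(f)}R<\infty$.

This holds for every such $f$, so $V^*(\uf;R)$ is empty by Theorem \ref{supports}(2). Thus $I/(\uf)$ has finite projective dimension over $Q/(\uf)$. It has grade zero, so $I=(\uf)$ by Theorem \ref{regularelement}.
\end{proof}

\section{Questions and examples}

We first show that the characteristic matters in Theorem \ref{ann} and in Corollary \ref{criterion}.

\begin{example}
Let $K$ have characteristic $p>0$, and let $R=K[[x,y,z]]/(xy-z^p)$. This is a singular normal domain. Its Jacobian ideal $(x,y)$ is generated by a regular sequence, so it has finite projective dimension. The quotient $R/(x,y)$ has length $p$, in agreement with the trace computation in Section 3.
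\end{example}

Theorem \ref{ann} does not extend to all Cohen--Macaulay rings, which is why the descent step is needed.

\begin{example}
Let $K$ have characteristic zero, and let $R=K[[t^3,t^4,t^5]]$. Give the variables $x,y,z$ the weights $3,4,5$. The defining equations $y^2-xz$, $x^3-yz$ and $z^2-x^2y$ have weights $8$, $9$ and $10$. Every $2\times2$ Jacobian minor has weight at least $8+9-4-5=8$. Hence
\[J(R)\subseteq t^8K[[t]]\subseteq t^3\mm.\]
So $J(R)$ annihilates $R/(t^3)$, which has projective dimension one. The inclusion $J(R)\subseteq\mm\cdot(t^3)$ is the one predicted by Theorem \ref{main}.
\end{example}

The bound in Corollary \ref{supportbound} cannot be improved.

\begin{example}
Let $K$ have characteristic zero, and let $R=K[[x_1,\dots,x_c]]/(x_1^2,\dots,x_c^2)$. Then $J_r=\mm^r$. For $1\le r\le c$, the module $M=R/(x_1,\dots,x_{c-r+1})$ is annihilated by $\mm^r$. Its cohomological support is a linear space of dimension exactly $c-r$.
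\end{example}

Over a singular complete intersection of codimension $c$ in characteristic zero, Theorem \ref{ann} shows that $V^*(J(R))$ is nonempty. It is all of $\PP^{c-1}$ when $c=1$. The same is true when $\dim R=0$, since $J(R)$ is then the socle. We do not know whether this always holds.

\begin{question}
Let $R$ be a singular geometric complete intersection in characteristic zero. Does $J(R)$ have maximal complexity? Equivalently, does $\tor_{\gg0}(J(R),M)=0$ imply that $\pd_RM<\infty$?
\end{question}

A sufficiently high power of an $\mm$-primary Jacobian ideal lies in a parameter ideal. So the argument of Section 3 cannot settle the next question on its own.

\begin{question}
Let $R$ be a singular geometric local domain in characteristic zero. Does every positive power of $J(R)$ have infinite projective dimension?
\end{question}

\end{document}
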